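\documentclass[10pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.25in]{geometry}

\title{Lehnert's conjecture for finitely presented groups\\ of finite cohomological dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{prop}[theorem]{Proposition}

\newcommand{\cocf}{co\mathcal{CF}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\gen}[1]{\langle #1\rangle}
\newcommand{\eps}{\varepsilon}

\begin{document}
\maketitle

\begin{abstract}
We show that a finitely presented, virtually torsion-free group with context free co-word problem either contains a free abelian group of infinite rank, or virtually embeds in a direct product of finitely many free groups. In the second case it embeds in R.~Thompson's group $V$. This proves Lehnert's conjecture for all finitely presented groups of finite virtual cohomological dimension. In particular, a group with a finite classifying space has context free co-word problem if and only if it is virtually a direct product of free groups. This excludes the closed hyperbolic surface groups, and also $\Z*\Z^2$, as Holt, Rees, R\"over and Thomas conjectured.
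\end{abstract}

\section{Introduction}

Two classical theorems identify a class of groups from the complexity of the word problem. By Anisimov \cite{An}, the groups with regular word problem are the finite ones. By Muller and Schupp \cite{MS}, together with Dunwoody \cite{Du}, the groups with context free word problem are the finitely generated virtually free ones. Bennett and Bleak \cite{BeBl} show that the latter are also the finitely generated demonstrable groups for R.~Thompson's group $V$.

The next class to consider is that of the $\cocf$ groups of Holt, Rees, R\"over and Thomas \cite{HRRT}. These are the finitely generated groups in which the words representing non-trivial elements form a context free language. Lehnert and Schweitzer \cite{LS} prove that $V$ is $\cocf$, and Lehnert \cite{Le} proposes a classification which takes the following form in \cite{BMN}.

\begin{conjecture}[Lehnert]
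A finitely generated group is $\cocf$ if and only if it embeds in $V$.
\end{conjecture}

A good deal is known about the subgroups of $V$. They share the known closure properties of the $\cocf$ groups \cite{BeBl}. The finitely generated ones are the groups with a faithful context free action \cite{BDPR,Ja}. Bleak and Salazar-D\'iaz \cite{BS} show that $\Z*\Z^2$ is not among them, and the recent preprint \cite{Cr} gives a criterion for a subgroup of $V$ to be virtually free. These arguments depend on the action of $V$ on Cantor space. An arbitrary $\cocf$ group comes only with a non-deterministic machine, and the obstructions in the literature are much weaker. For example, polycyclic $\cocf$ groups are virtually abelian \cite{HRRT}, and there are bounds on the orders of torsion elements \cite{BBIP}.

Our main result establishes the conjecture for a large class of groups, and identifies the groups that occur. We write $\Z^\infty$ for the free abelian group of countably infinite rank.

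\begin{theorem}\label{main}
Let $G$ be a finitely presented, virtually torsion-free group which does not contain $\Z^\infty$. The following are equivalent:
\begin{enumerate}
\item $G$ is $\cocf$;
\item $G$ embeds in $V$;
\item a finite index subgroup of $G$ embeds in a direct product of finitely many free groups.
\end{enumerate}
\end{theorem}

The hypotheses hold for every finitely presented group of finite virtual cohomological dimension. A stronger finiteness assumption gives a sharper answer.

\begin{corollary}\label{typeF}
Suppose a finite index subgroup of $G$ has a finite classifying space. Then $G$ is $\cocf$ if and only if it is virtually a direct product of finitely many finitely generated free groups. In particular $\Z*\Z^2$ is not $\cocf$, and the fundamental group of a closed aspherical manifold is $\cocf$ only if it is virtually abelian.
\end{corollary}

Thus the class $\cocf$ is not closed under free products, as conjectured in \cite{HRRT}. Finite presentability enters only at the end of the proof, and without it we still obtain the following.

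\begin{theorem}\label{noflat}
A virtually torsion-free $\cocf$ group is virtually free or contains $\Z^2$.
\end{theorem}

We do not settle Lehnert's conjecture in general. Conclusion (3) fails for Thompson's group $F$, which contains $\Z^\infty$, and for Houghton's group $H_3$, which is not virtually torsion-free. We do not know whether finite presentability can be dropped from Theorem \ref{main}.

\subsection{Grammars and paths}

Being $\cocf$ does not depend on the finite generating set, and it passes to finitely generated subgroups \cite{HRRT}. Given a $\cocf$ group $G$, we fix a finite symmetric generating set and a grammar in Chomsky normal form for the co-word problem (see \cite{HU}). Let $\Gamma$ be its set of variables. For $A\in\Gamma$, let $S_A\subseteq G$ be the set of elements represented by words derived from $A$. If $A$ is the start variable, then $1\notin S_A$.

Unless we say otherwise, a \emph{path} is an edge path in the Cayley graph of $G$, and a \emph{loop} is a closed path of positive length. We write $|f|$ for the length of a path $f$ and $xf$ for its left translate by $x$. A derivation of the label of a path is a binary tree whose leaves are the successive edges of the path. Each node carries a variable, and its \emph{yield} is the subpath formed by the leaves below it.

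\subsection{Actions and the space of subgroups}

Groups act on the right, and a \emph{coset} of $K$ is always of the form $Kx$. A subgroup is \emph{virtually normal} if its normaliser has finite index. The space $\mathrm{Sub}(G)\subseteq\{0,1\}^G$ of subgroups is compact, and $G$ acts on it by conjugation. Its minimal closed invariant subsets are the uniformly recurrent subgroups of \cite{GW}. We say that a subgroup $P$ is \emph{approximated} in a set $Y$ of points of a $G$-set if every finite subset of $P$ fixes some point of $Y$.

\subsection{On the proof}

We extract from the grammar a family $\cK$ of subgroups of $G$, which stand in for the stabilisers of germs in Cantor space. They have two properties. Finitely many of their cosets cut the Cayley graph, and under iteration of any element there are only finitely many limiting stabilisers to consider. The first property extends the triangulation argument of \cite{MS}.

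In the absence of $\Z^\infty$, we then find finitely many members of $\cK$ with trivial intersection, and after that a single member which meets a virtually normal subgroup trivially. For subgroups of $V$, a passage from finitely many points to one point is also the plan of \cite{Cr}, and our use of commutators and disjoint supports is in the spirit of \cite{BS}. Here the passage is made by the minimax theorem and Ramsey's theorem. Finally, the cuts give virtually free quotients.

\section{The Main Results}

Until the proofs of Theorems \ref{main} and \ref{noflat}, $G$ is a torsion-free $\cocf$ group.

\subsection{Absorbing monoids cut the Cayley graph}

Let $\nu$ be a node of a derivation tree, with variable $A$ and with yield running from $x$ to $y$. Put $T_\nu=xS_Ay^{-1}$. Then
\begin{equation}\label{prod}
1\in T_\nu,\qquad\text{and}\qquad T_{\nu'}T_{\nu''}\subseteq T_\nu\ \text{ if $\nu',\nu''$ are the left and right children of $\nu$.}
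\end{equation}
In particular these sets increase towards the root.

Let $M$ be a submonoid of $G$, with group of units $M^\times=M\cap M^{-1}$. A triple $(A,x,y)$ is an \emph{$M$-chord} if $1\in xS_Ay^{-1}\subseteq M$, and we then say that $x$ and $y$ are \emph{$M$-adjacent} (in either order). A path from $x$ to $y$ is \emph{$M$-parsed} if its label is derived from a variable $A$ such that $(A,x,y)$ is an $M$-chord. By \eqref{prod}, every node of such a derivation gives an $M$-chord. Translating by $g$ carries these notions for $M$ to the same notions for $gMg^{-1}$.

\begin{lemma}\label{degree}
The elements $M$-adjacent to a given $x\in G$ lie in at most $2|\Gamma|$ cosets of $M^\times$.
\end{lemma}

\begin{proof}
Let $(A,x,y)$ and $(A,x,z)$ be $M$-chords. Since $x^{-1}y\in S_A$, we have $yz^{-1}\in xS_Az^{-1}\subseteq M$. By symmetry $zy^{-1}\in M$. Chords $(A,y,x)$ and $(A,z,x)$ are treated in the same way.
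\end{proof}

\begin{lemma}\label{line}
Let $w$ be a word representing $t\ne1$, and let $\gamma:\Z\to G$ be the path labelled $\cdots www\cdots$ with $\gamma(n|w|)=t^n$. There is $\ell\ge1$ such that, for every submonoid $M$, either $t^d\in M^\times$ for some $1\le d\le\ell$, or $|i-j|\le\ell$ whenever $\gamma(i)$ and $\gamma(j)$ are $M$-adjacent.
\end{lemma}

\begin{proof}
Consider an $M$-chord $(A,t^mp,t^nq)$, where $p$ and $q$ are prefixes of $w$. The set $I=\{u\in\Z:t^u\in pS_Aq^{-1}\}$ is one of finitely many sets which do not depend on $M$. It contains $n-m$, and $t^{u-(n-m)}\in M$ for all $u\in I$. If $n-m$ is the least or the greatest element of $I$, then it is bounded. Otherwise the submonoid $\{u:t^u\in M\}$ of $\Z$ has elements of both signs. It is then a subgroup, and it contains the least positive difference of two elements of $I$.
\end{proof}

\begin{definition}
A submonoid $M$ \emph{$c$-absorbs} a loop $f$ if some subpath of $\cdots fff\cdots$, of length at least $2|f|$, is a concatenation of $M$-parsed paths whose endpoints together lie in at most $c$ cosets of $M^\times$. It is \emph{absorbing} if, for some $c$, it $c$-absorbs every loop. We write $\cK$ for the set of unit groups of absorbing submonoids.
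\end{definition}

The set $\cK$ is closed under conjugation. We will construct members of it in Section \ref{types}. First we show what they are good for.

\begin{prop}\label{cut}
Let $K\in\cK$, and let $(h_n)_{n\in\Z}$ be a sequence of one of the following kinds.
\begin{enumerate}
\item[(a)] $h_n=t^n$, where $t\neq1$ and $K\cap\gen t=1$.
\item[(b)] $(h_n)$ is a path in a Cayley graph of a finitely generated subgroup $H$, the subgroup $H\cap K$ is normal in $H$ with torsion quotient, and $(h_n)$ projects to a geodesic of this quotient.
\end{enumerate}
Then there is a finite union $U$ of cosets of $K$ such that, for all large $n$, every path from $h_{-n}$ to $h_n$ meets $U$.
\end{prop}

\begin{proof}
Write $K=M^\times$, where $M$ $c$-absorbs every loop. Join consecutive terms by fixed words, one for each value of $h_n^{-1}h_{n+1}$. This gives a path $\gamma:\Z\to G$ which visits each coset of $K$ finitely often.

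There is $\ell$ such that $|i-j|\le\ell$ whenever $\gamma(i)$ and $\gamma(j)$ are $M$-adjacent. In case (a) this is Lemma \ref{line}. In case (b), consider an $M$-chord $(A,h_mp,h_nq)$, where $p,q$ are prefixes of the fixed words. The set $H\cap pS_Aq^{-1}$ contains $h_m^{-1}h_n$. Choose an element $v$ of it which depends only on $(A,p,q)$. Then $h_mvh_n^{-1}\in M\cap H$. This element has a positive power in $K$, so it is a unit of $M$. Thus $h_mv$ and $h_n$ have the same image in $H/(H\cap K)$, and $|m-n|$ is bounded.

Choose $c+1$ \emph{windows} $\gamma([m-\ell,m+\ell])$, no two of which meet a common coset of $K$. Let $U$ be the union of the cosets which contain an element $M$-adjacent to a vertex of a window. By Lemma \ref{degree} this is a finite union. Suppose that $n$ is large and that some path from $h_n$ to $h_{-n}$ avoids $U$. Let $f$ be the loop which follows $\gamma$ from $h_{-n}$ to $h_n$ and returns by this detour. Take $M$-parsed paths which witness that $f$ is $c$-absorbed. One window, with centre $m$ say, contains none of their endpoints.

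A position on $\cdots fff\cdots$ has \emph{height} $i$ if it is the position of $\gamma(i)$ in the first part of a copy of $f$. Positions inside the detour have no height. For positions $u,v$ of heights $i,j$, put $\omega(u,v)=1$ if $i\le m<j$ and $\omega(u,v)=-1$ if $j\le m<i$. Put $\omega(u,v)=0$ in all other cases. If $u,v$ are $M$-adjacent and $\omega(u,v)\ne0$, then both are in the window.

Consider a node whose children run from $u$ to $v$ and from $v$ to $v'$. These three positions are pairwise $M$-adjacent, and we claim that $\omega(u,v')=\omega(u,v)+\omega(v,v')$. This is clear if all three have heights. If one is inside the detour, then the other two are not in the window, and all three terms vanish. So the sum of $\omega$ over the leaves of our trees equals its sum over the roots, which is zero. But the sum over the leaves counts the passages from $\gamma(m)$ to $\gamma(m+1)$, and there is at least one.
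\end{proof}

\begin{corollary}\label{parallel}
Let $K\in\cK$ and $t\ne1$, with $K\cap\gen t=1$. The cosets $Kg$ for which $g\gen tg^{-1}\cap\gen t\ne1$ lie in finitely many $\gen t$-orbits. Consequently, every member of $\cK$ meets every copy of $\Z^2$ in $G$ non-trivially.
\end{corollary}

\begin{proof}
Take $U$ from Proposition \ref{cut}(a), and a word $w$ for $t$. Suppose $t^mg=gt^{m'}$ with $m>0$. Go from $t^{-mn}$ to $t^{mn}$ by reading a word for $g$, then $w^{2m'n}$, then a word for $g^{-1}$. For large $n$ the first and last parts avoid $U$, so the middle part meets it. Thus $Kgt^ip\subseteq U$ for some $i$ and some prefix $p$ of $w$, which gives the first statement. If $\gen{t,g}\cong\Z^2$ met $K$ trivially, the cosets $Kg^n$ would lie in distinct $\gen t$-orbits.
\end{proof}

\subsection{Often repeated loops are absorbed}

The next lemma is our only pumping argument. It uses marked letters, as in Ogden's lemma \cite{Og}.

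Let $f_1,\dots,f_p$ be loops, and put
\[c_i=2|\Gamma|\max\{1,|f_1|,\dots,|f_{i-1}|\}.\]
Note that $c_i$ is known before $f_i$ is chosen. Let $u_i$ be a path from $1$ to the base point of $f_i$. Given positive exponents $m_i$, the associated \emph{round} is the loop
\[\rho=u_1f_1^{m_1}u_1^{-1}\cdots u_pf_p^{m_p}u_p^{-1}.\]
We consider paths of the form
\begin{equation}\label{rounds}
z_0\rho_1z_1\cdots\rho_nz_n,\qquad n\ge1,\quad \rho_j=g_j\rho,\quad g_j\in G,\quad |z_j|\le\lambda .
\end{equation}
Given a derivation tree for the label of such a path, let $M_j$ be the monoid generated by
\begin{itemize}
\item the sets $T_\nu$, for nodes $\nu$ whose yield lies in $\rho_j$;
\item the groups $\{h:hT_\nu=T_\nu\}$, for nodes whose first leaf lies in $\rho_j$;
\item the groups $\{h:T_\nu h=T_\nu\}$, for nodes whose last leaf lies in $\rho_j$.
\end{itemize}

\begin{lemma}\label{pump}
Given the $f_i$, the $u_i$ and $\lambda$, the exponents can be chosen so that the following holds for every path \eqref{rounds} and every derivation tree for its label. For more than $n/4$ values of $j$, the monoid $M_j$ $c_i$-absorbs $g_jf_i$ for all but at most eight values of $i$.
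\end{lemma}

\begin{proof}
Call the translates of $f_i^{m_i}$ in \eqref{rounds} the \emph{blocks} of \emph{index} $i$. Mark the first and last leaf of every block, and all leaves outside the blocks. There are at most $Cn$ marked leaves, where $C$ is independent of $n$ and of the exponents.

A \emph{strip} is a maximal chain $\nu_0,\dots,\nu_q$ of nodes, each a child of the one before, which all have the same non-empty set of marked leaves. There are fewer than $2Cn$ strips. Removing the yield of $\nu_q$ from that of $\nu_0$ leaves a left and a right \emph{side}. The sides partition the unmarked leaves. Each non-empty side lies in a block, and the two sides of a strip do not lie in the same block.

Call two blocks of equal index \emph{linked} if they contain the two sides, both non-empty, of some strip. Number the blocks from $1$ to $np$. A linked pair gives an interval whose length is a positive multiple of $p$. Since yields are nested or disjoint, two such intervals are nested or have disjoint interiors. By induction on $r$, one of them of length $rp$ contains at most $2r-1$ of them. So there are fewer than $2n$ linked pairs, and fewer than $4n$ linked blocks. Hence fewer than $n/2$ rounds contain more than eight linked blocks. Also, fewer than $n/4$ rounds contain more than $16C$ non-empty sides.

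Let $\rho_j$ be one of the remaining rounds, and suppose its block of index $i$ is not linked. We show that $M_j$ $c_i$-absorbs $g_jf_i$, provided $m_i$ is large in terms of the given data and of $m_{i+1},\dots,m_p$. This suffices, as we can choose $m_p,\dots,m_1$ in turn.

The block contains a side of length at least $(m_i-2)/16C$. By symmetry we take it to be the left side of a strip $\nu_0,\dots,\nu_q$. Let $\nu_h$ have variable $A_h$ and run from $x_h$ to $y_h$. The vertices $x_h$ divide the side into yields of nodes, and these pieces are $M_j$-parsed. If some piece has length at least $2|f_i|$ we are done, so assume not.

The right side is empty or lies in a block of some index $i'\ne i$. Thus the number of distinct triples $(A_h,x_h,y_h)$, and hence of terms in the decreasing sequence $T_{\nu_h}$, is bounded independently of $m_i$. If $i'>i$, so is the number of times that $y_h$ changes. For large $m_i$ there is therefore an interval of values of $h$, spanning at least $2|f_i|$ edges of the left side, on which $T_{\nu_h}$ is a constant set $T$ and $y_h$ takes at most $\max\{1,|f_1|,\dots,|f_{i-1}|\}$ values. If $(A_h,y_h)=(A_{h'},y_{h'})$ in this interval, then $x_{h'}x_h^{-1}T=T$, so $x_{h'}x_h^{-1}\in M_j^\times$. The corresponding vertices $x_h$ thus lie in at most $c_i$ cosets.
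\end{proof}

\begin{corollary}\label{use}
\begin{enumerate}
\item[(a)] With these exponents, suppose a path \eqref{rounds} is $M$-parsed. Then for some $j$, the monoid $M$ $c_i$-absorbs $g_jf_i$ for all but at most eight values of $i$.
\item[(b)] For any loops $f_1,\dots,f_p$ and any $g\ne1$, there is a submonoid $M$ with $g\notin M^\times$ which $c_i$-absorbs $f_i$ for all but at most eight values of $i$.
\end{enumerate}
\end{corollary}

\begin{proof}
(a) We have $1\in T_\nu\subseteq M$ for all $\nu$, so $M_j\subseteq M$.

(b) Let $z$ be a path from $1$ to $g$, choose exponents for $\lambda=|z|$, and derive the label of $\rho^nz$ from the start variable. The set $T$ at the root does not contain $g^{-1}$.

For each $j$, let $h_j$ be either $1$ or one of the listed generators of $M_j$. In the second case attach it to a node from which it comes. By induction from the leaves, using \eqref{prod}, the product in order of $j$ of the elements attached at or below a node $\nu$ lies in $T_\nu$. Indeed, a generator of the first kind attached to $\nu$ is the only such element, one of the second kind comes first, and one of the third kind comes last. Hence $h_1\cdots h_n\in T$.

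There are finitely many possibilities for the generating set of $M_j$, independently of $n$. Choose $q$ so that, whenever one of the possible monoids contains $g^{-1}$, it is a product of at most $q$ generators. For large $n$, some $q$ of the values of $j$ given by Lemma \ref{pump} have the same generating set. The monoid it generates cannot contain $g^{-1}$.
\end{proof}

\subsection{Every element has finitely many limiting stabilisers}\label{types}

An element of $V$ has finitely many attracting and repelling periodic points. The following proposition replaces this fact.

\begin{prop}\label{tame}
Let $t\ne1$. There are an integer $a\ge1$ and a finite set $\cP(t)\subseteq\cK$ of subgroups normalised by $t^a$, and for each $c$ there are a loop $f$, an integer $e\ge1$ and a function $n_0:G\to\mathbb N$, with the following property. Whenever a submonoid $M$ $c$-absorbs $xf$, the point $y=M^\times x$ of $M^\times\backslash G$ satisfies:
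\begin{enumerate}
\item[(T)] either $yt^e=y$, or there are $P\in\cP(t)$ and $\sigma=\pm1$ such that each $k\in P$ fixes $yt^{\sigma an}$ for all $n\ge n_0(k)$.
\end{enumerate}
\end{prop}

\begin{proof}
Take $w$, $\gamma$ and $\ell$ as in Lemma \ref{line}. Put $\theta=|\Gamma||w|(2\ell+1)$, $b=(\theta+2)\ell$ and $a=(2b)!$. For a set $T=\gamma(i)S_A\gamma(j)^{-1}$ with $|i-j|\le\ell$, let $M_T$ be the monoid generated by all the sets $t^{an}Tt^{-an}$, $n\in\Z$. There are finitely many monoids $M_T$. Let $\cP(t)$ consist of the unit groups of those which are absorbing.

Choose a non-empty list of loops $f_1,\dots,f_p$, one at a time, so that for every $M_T$ which is not absorbing there are nine values of $i$ for which it does not $c_i$-absorb $f_i$. Fix the paths $u_i$. The number $v$ of distinct vertices of a round does not depend on the exponents. Given $c$, let $N\ge\ell$ be a multiple of $a$ which is large compared with $c$, $v$ and $b$. Choose exponents by Lemma \ref{pump} for $\lambda=N|w|$. Let $f$ be the loop which follows $\rho$, then $\gamma$ from $1$ to $t^N$, then $t^N\rho$, and then $\gamma$ back to $1$. We call the parts along $\gamma$ \emph{passes}, and say that the position of $\gamma(i)$ on a pass has \emph{height} $i$. Put $e=N!$.

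By translating we may assume that $x=1$. Suppose that $M$ $c$-absorbs $f$, and that $t^e\notin K=M^\times$. Then each coset of $K$ contains at most $|w|$ of the vertices $\gamma(0),\dots,\gamma(N|w|)$. Call a height $i$ \emph{spoiled} if $\gamma(i)$ lies in one of the $c$ cosets of endpoints, or is $M$-adjacent to a vertex of $\rho$ or $t^N\rho$. By Lemma \ref{degree}, at most $|w|(c+4|\Gamma|v)$ heights are spoiled. As $N$ is large, there is an interval $J=[i_0-b,i_0+b]$ of unspoiled heights.

In one of the $M$-parsed paths there is a leaf which starts at height $i_0$. Follow its ancestors towards the root. If a node starts at a height $i\in J$, then by Lemma \ref{line} it ends on a pass at a height within $\ell$ of $i$, and its parent also starts on a pass at such a height. The root does not start at a height in $J$. So we meet $\theta+1$ nested nodes which start at distinct heights $i$ with $\ell<|i-i_0|\le b$. Two of them have the same variable, the same value of $i$ modulo $|w|$, and the same difference between their final and initial heights. Let $\nu$ be the outer one, and put $T=T_\nu\subseteq M$. The set at the inner node is $t^dTt^{-d}$, where $0<|d|\le2b$. It is contained in $T$, so with $\sigma$ the sign of $d$ we get
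\begin{equation}\label{cone}
t^{\sigma a}Tt^{-\sigma a}\subseteq T .
\end{equation}

The yield of $\nu$ contains our leaf, starts more than $\ell$ from height $i_0$, and has its two ends at heights differing by at most $\ell$. So it does not lie in one pass, and it has the form \eqref{rounds} with every $g_j\in\{1,t^N\}$. It is $M_T$-parsed, and $t^N$ normalises $M_T$. By Corollary \ref{use}(a) and the choice of the $f_i$, the monoid $M_T$ is absorbing. Thus $P=M_T^\times\in\cP(t)$.

Let $k\in P$. By \eqref{cone}, both $t^{\sigma an}k^{\pm1}t^{-\sigma an}$ are products of elements of $T$ for all large $n$, so they lie in $K$. Only finitely many sets $T$ can occur for the given $N$. The threshold for $n$ can therefore be chosen independently of $M$.
\end{proof}

Call a point of a $G$-set \emph{$(t,c)$-tame} if it satisfies (T). This is a closed condition on its stabiliser in $\mathrm{Sub}(G)$. Replacing $e$ by a multiple and increasing $n_0$, we arrange that $n_0\ge1$ and that $(t,c)$-tame implies $(t,c')$-tame for $c'\ge c$.

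\begin{corollary}\label{supply}
\begin{enumerate}
\item[(a)] For each $K\in\cK$ there is $c$ such that every point of $K\backslash G$ is $(t,c)$-tame for every $t\ne1$.
\item[(b)] For each $t\ne1$ and each $r$ there is $c$ with the following property. For all $g\ne1$ and $x_1,\dots,x_r\in G$, some $G$-set has a point $y$, moved by $g$, such that $yx_1,\dots,yx_r$ are $(t,c)$-tame.
\end{enumerate}
\end{corollary}

\begin{proof}
Part (a) is immediate. For (b), define loops $f_1,\dots,f_{9r}$ in turn, taking $f_i$ to be the translate by $x_{\lceil i/9\rceil}$ of the loop that Proposition \ref{tame} gives for $c_i$. The numbers $c_i$ depend only on $t$. Put $c=c_{9r}$ and apply Corollary \ref{use}(b).
\end{proof}

\subsection{Finitely many stabilisers have trivial intersection}

From now on we also assume that $G$ does not contain $\Z^\infty$.

\begin{prop}\label{finite}
\begin{enumerate}
\item[(a)] Some finite subset of $\cK$ has trivial intersection.
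\item[(b)] Let $K\in\cK$, and let $R\le G$ act faithfully on an $R$-invariant subset $Y$ of $K\backslash G$. Then there are finitely many members of $\cK$, each approximated in $Y$, whose intersection meets $R$ trivially.
\end{enumerate}
\end{prop}

\begin{proof}
We treat the two parts together, putting $R=G$ in (a). Let $1\neq t\in R$. In (a), put $\cQ(t)=\cP(t)$ and take $c$ from Corollary \ref{supply}(b), for a large absolute constant $r$. In (b), let $\cQ(t)$ consist of the members of $\cP(t)$ approximated in $Y$, and take $c$ from Corollary \ref{supply}(a). In either case, each $g\in R\setminus\{1\}$ moves a point $y$ for which any $r$ prescribed points $yx$, $x\in R$, satisfy (T) with $P\in\cQ(t)$.

First, \emph{some $P\in\cQ(t)$ meets $\gen t$ trivially.} Otherwise they all contain a common power $t^d\neq1$, and then $t^{de}$ fixes every point which satisfies (T).

Second, \emph{if $k\in R$ lies in every member of $\cQ(t)$, then $k$ commutes with $t^{2ae}$.} Let $m$ be a multiple of $ae$ with $m\ge an_0(k)$. Put $s=t^m$ and $k_i=s^{2i}ks^{-2i}$. Let $\Pi$ be the set of points fixed by $s$, and let $W_i$ be the set of points outside $\Pi$ which are moved by $k_i$. Applying (T) at $ys^{2i+1}$ and at $ys^{2i-1}$ gives:
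\begin{equation}\label{window}
\text{a point $y\in W_i$ is fixed by $k_j$ for all $j\ne i$.}
\end{equation}
Each calculation below uses \eqref{window} a bounded number of times, at points and indices which can be listed in advance. So $r$ can be fixed beforehand.

If $y\in\Pi$, then $yk_i=yks^{-2i}$. Thus either $yk_i=yk\in\Pi$ for all $i$, or $yk_i\in W_i$ for all $i$. Let $\Pi'$ be the set of $y\in\Pi$ of the second kind. The element $k_3k_4^{-1}$ moves only points of $\Pi'\cup W_3\cup W_4$. The element $h=k_1k_2^{-1}$ fixes $W_3\cup W_4$ pointwise and sends $\Pi'$ into $W_1$. Hence $u=h^{-1}k_3k_4^{-1}h$ moves only points of $W_1\cup W_3\cup W_4$. Let $u_n=s^{8n}us^{-8n}$, which is obtained from $u$ by adding $4n$ to every index. By \eqref{window}, a point moved by one $u_n$ is fixed by all the others.

It follows that the $u_n$ commute, by testing a commutator at a point which it moves. Suppose $u\ne1$. For $d\ne0$, a point moved by $u_n^d$ is fixed by every $u_{n'}$ with $n'\neq n$. So the $u_n$ form a basis of a copy of $\Z^\infty$, which is excluded. Therefore $k_3=k_4$, that is, $k$ commutes with $t^{2m}$. The same holds for $m+ae$, and the second claim follows.

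If the proposition fails, we can choose non-trivial $t_1,t_2,\ldots\in R$ such that $t_j$ lies in every member of $\cQ(t_i)$ for all $i<j$. By the second claim, suitable non-trivial powers of the $t_i$ commute. By the first claim these powers are independent, as one sees from the least index that occurs in a relation. Again we have found $\Z^\infty$.
\end{proof}

\subsection{One stabiliser is enough}

This subsection proves the following.

\begin{prop}\label{one}
Every non-trivial virtually normal subgroup of $G$ contains a non-trivial virtually normal subgroup $R$ of $G$ such that $R\cap K=1$ for some $K\in\cK$.
\end{prop}

We begin by choosing $R$. Take $K_1,\dots,K_r\in\cK$ with trivial intersection. In the orbit closure of this tuple in $\mathrm{Sub}(G)^r$, take a point $(L_1,\dots,L_r)$ of a minimal closed invariant set. The $L_i$ again have trivial intersection. Among the non-trivial virtually normal subgroups of $G$ inside the given one, let $R$ lie in as many of the $L_i$ as possible. Let $L$ be one of the $L_i$ which does not contain $R$. Let $G_1$ be a finite index normal subgroup of $G$ which normalises $R$, and replace $R$ by $R\cap G_1$.

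Let $\Omega$ be the closure of the $G_1$-orbit of $L$. It is $G_1$-minimal, because a minimal $G$-space is a finite union of minimal $G_1$-spaces. We have:
\begin{equation}\label{faithful}
\text{no member of $\Omega$ contains a non-trivial subgroup of $R$ which is virtually normal in $G$.}
\end{equation}
Indeed, such a subgroup would have finitely many conjugates. The members of $\Omega$ containing one of its $G_1$-conjugates would form a closed invariant set, which would contain $L$. This is contrary to the choice of $R$.

Let $\cK_0$ be the set of members of $\cK$ which are contained in a member of $\Omega$. It is invariant under $G_1$. By compactness, $P\in\cK$ lies in $\cK_0$ as soon as each finite subset of $P$ lies in a member of $\Omega$. All random elements below take finitely many values.

\begin{lemma}\label{random}
There is a non-empty finite set $\cP\subseteq\cK_0$ with the following property. Given finite sets $\cQ\subseteq\cK_0$ and $F\subseteq G$, and $\eps>0$, there is a random element $v\in G_1$ such that, for each $Q\in\cQ$ and $g\in G_1$, with probability at least $1-\eps$ the point $Qgv$ is fixed by $P\cap F$ for some $P\in\cP$.
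\end{lemma}

\begin{proof}
Fix $1\ne s\in R$, and put $\cP_0=\cP(s)\cap\cK_0$. Let $Y$ be a $G_1$-invariant set of $(s,c)$-tame points whose stabilisers lie in members of $\Omega$. For points of $Y$, the subgroup $P$ in (T) belongs to $\cP_0$. By \eqref{faithful}, applied to the normal closure of $s^e$ in $G_1$, every member of $\Omega$ omits a $G_1$-conjugate of $s^e$. By compactness there are $b_1,\dots,b_q\in G_1$ such that every point of $Y$ is moved by one of the elements $s_i=b_is^eb_i^{-1}$. Put
\[\cP_Y=\{b_iPb_i^{-1}:P\in\cP_0,\ 1\le i\le q\}.\]

Given $F$, call a point \emph{good} if it is fixed by $P\cap F$ for some $P\in\cP_Y$. Suppose $s_i$ moves $y\in Y$. If $n$ and $n'$ are far apart, then (T), applied at a point $yb_is^{aem}$ with $m$ midway between them, shows that $ys_i^{an}$ or $ys_i^{an'}$ is good. So the number of $n$ for which $ys_i^{an}$ is not good is bounded independently of $y$. Now take $v=s_1^{an_1}\cdots s_q^{an_q}$, with the $n_i$ independent and uniform in a long interval. Apply the factors to $y$ in turn. At step $i$, either $s_i$ fixes the current point, or the next point is good with probability close to $1$. The second alternative occurs at least once. Hence $yv$ is good with probability close to $1$, uniformly in $y\in Y$.

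Since tameness is a closed condition, we may take $Y$ to be the $G_1$-orbit of the coset $L$. So $\cP_0$ is non-empty. Now let $Y_0$ be the union of the $G_1$-orbits of the cosets $P\in\cP_0$, put $\cP=\cP_{Y_0}$, and construct $v_0$ as above for $Y_0$ and $F$.

Let $Y$ be the corresponding union for $\cQ$. Construct $v_1$ for $Y$ and for the finite set $F'$ which is the union of all the values of $v_0Fv_0^{-1}$. For $y\in Y$, the point $yv_1$ is with high probability fixed by $P'\cap F'$, where $P'\in\cP_Y$. This $P'$ is the stabiliser of a point $y_0\in Y_0$. Every element of $F$ which fixes $y_0v_0$ then fixes $yv_1v_0$. So $v=v_1v_0$, with independent factors, is as required.
\end{proof}

Suppose, for a contradiction, that $R\cap P\ne1$ for all $P\in\cP$. Choose a finite set $X\subseteq R\setminus\{1\}$ which realises all the sets $\{P\in\cP:x\in P\}$ with $x\in R\setminus\{1\}$. The minimax theorem gives probability measures $\mu$ on $\cP$ and $\xi$ on $X$, and a number $\alpha>0$, such that
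\begin{equation}\label{minimax}
\mu\{P:x\in P\}\le\alpha\quad(1\ne x\in R),\qquad\qquad \xi(P\cap X)\ge\alpha\quad(P\in\cP).
\end{equation}
Let $I$ be the support of $\mu$, and put $m=2^{|I|}$. For $g\in G_1$ and $k\in R$, define
\[\Phi(g,k)=\{P\in I: k\text{ fixes the coset }Pg\}.\]
Since $G_1$ normalises $R$, we have
\begin{equation}\label{bound}
\mu(\Phi(g,k))\le\alpha\qquad\text{whenever }k\ne1 .
\end{equation}
We say that $k$ is \emph{full at $g$} if equality holds. A random element of $R\setminus\{1\}$ is \emph{$\eps$-full} if, for each $g\in G_1$, it is full at $g$ with probability at least $1-\eps$.

Such elements exist. Take $v$ from Lemma \ref{random}, with $\cQ\supseteq I$ and $F=X$, and let $k=vxv^{-1}$ for a fixed $x$ in the support of $\xi$. Suppose that for each $P\in I$ we are given some $P^*\in\cP$ such that $P^*\cap X$ fixes $Pgv$. For each $x'\in X$, the set $\{P\in I:x'\in P^*\}$ lies in $\Phi(g,vx'v^{-1})$. So its measure is at most $\alpha$, while by \eqref{minimax} the $\xi$-average of its measure is at least $\alpha$. Consequently
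\begin{equation}\label{exact}
\Phi(g,k)=\{P\in I:x\in P^*\},\qquad\text{and $k$ is full at $g$.}
\end{equation}

The heart of the argument is that two nearly full random elements which agree at one place agree everywhere.

\begin{lemma}\label{agree}
For every $\delta>0$ there is $\eps>0$ with the following property. Let $j$ and $k$ be $\eps$-full random elements, let $g_0,g_1\in G_1$, and let $B_0,B,B'\subseteq I$. If the events
\[\{\Phi(g_0,j)=B_0,\ \Phi(g_1,j)=B\}\qquad\text{and}\qquad\{\Phi(g_0,k)=B_0,\ \Phi(g_1,k)=B'\}\]
both have probability at least $\delta$, then $B=B'$.
\end{lemma}

\begin{proof}
We take $\eps<\delta$, so that $B_0$, $B$ and $B'$ all have measure $\alpha$. Suppose $B\ne B'$. Then $\alpha<1$ and $B\not\subseteq B'$. Condition $j$ and $k$ on the respective events, which leaves them $(\eps/\delta)$-full. Independently, take one sample $k$ and $n$ samples $j_1,\dots,j_n$, where $n$ is large in terms of $m$. If $\eps$ is small enough, then by a union bound there is an outcome with the following property. Whenever $0\le p,q\le m$ and $i_1<\dots<i_p<i$, and $z=g_1j_{i_1}\cdots j_{i_p}$, the element $k$ is full at $z$ and $j_i$ is full at $zk^q$.

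By Ramsey's theorem we can pass to a subsequence, renumbered $j_1,\dots,j_{m+1}$, on which $\Phi(zk^q,j_i)$ depends only on $p$ and $q$, and on which the triviality of $j_{i_1}\cdots j_{i_p}$ depends only on $p$. For $1\le p\le m$ these products are non-trivial. For otherwise, comparing the products which omit one of $j_1,\dots,j_{p+1}$ gives $j_1=\dots=j_{p+1}$, and then $j_1^p=1$.

Put $z_p=g_1j_1\cdots j_p$. Choose $0\le p<p'\le m$ with $\Phi(z_p,k)=\Phi(z_{p'},k)$, and call this set $C$. It has measure $\alpha$. For $P\in B$ we have $Pz_p=Pg_1$. Hence $\Phi(z_p,j_i)=B$ for all $i$, by \eqref{bound}, and $B\cap C=B\cap B'$ has measure less than $\alpha$.

Next choose $0\le q<q'\le m$ for which the sets $\Phi(z_pk^q,j_i)$ and $\Phi(z_pk^{q'},j_i)$, $i>p$, coincide. This common set has measure $\alpha$. It meets $C$ in $B\cap C$, because $k$ fixes $Pz_p$ for $P\in C$. So it has an element $P_0\notin C$. Now put
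\[z=z_pk^q,\qquad \hat\jmath=j_{p+1}\cdots j_{p'}\ne1,\qquad \hat k=k^{q'-q}\ne1 .\]
For $P\in C$, the element $\hat k$ fixes both $Pz=Pz_p$ and $Pz\hat\jmath=Pz_{p'}$. The element $\hat\jmath$ fixes both $P_0z$ and $P_0z\hat k$. Therefore $\hat\jmath\hat k\hat\jmath^{-1}\hat k^{-1}$ fixes $Pz$ for all $P\in C\cup\{P_0\}$. By \eqref{bound} it is trivial.

Both $\hat\jmath$ and $\hat k$ fix $Pg_0$ for all $P\in B_0$. Take $P_1\in I\setminus B_0$. By \eqref{bound}, the abelian group $\gen{\hat\jmath,\hat k}$ meets $g_0^{-1}P_1g_0\in\cK$ trivially. By Corollary \ref{parallel} it is cyclic. So $\hat\jmath$ and $\hat k$ have a common non-trivial power, which fixes $Pz$ for all $P\in C\cup\{P_0\}$. This contradicts \eqref{bound}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{one}]
Let $G_0$ be the intersection of all subgroups of index at most $m$ in $G_1$. It has finite index. For $P\in I$, let $Y_P$ be the $G_0$-orbit of the coset $P$. By \eqref{faithful}, the group $R\cap G_0$ acts faithfully on $Y_P$. Proposition \ref{finite}(b) gives a finite set $\cQ_P\subseteq\cK$ of subgroups approximated in $Y_P$ whose intersection meets $R\cap G_0$, and hence $R$, trivially. These subgroups lie in $\cK_0$.

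Let $\cQ$ be the union of $I$ and all the $\cQ_P$. Choose $\delta$ small in terms of $m$ and $|\cQ|$, and then choose $\eps<\delta$ by Lemma \ref{agree}. Form $k=vxv^{-1}$ as above, for this $\cQ$ and $\eps$. There is $B_0\subseteq I$ such that the event $E=\{\Phi(1,k)=B_0\}$ has probability at least $1/m$. Then $\mu(B_0)=\alpha$, so $B_0$ is non-empty.

For each $g\in G_1$ there is a set $S(g)$ such that the event $E\cap\{\Phi(g,k)=S(g)\}$ has probability at least $\delta$. By Lemma \ref{agree} there is only one such set. Therefore
\begin{equation}\label{almost}
\Pr\bigl(E\cap\{\Phi(g,k)\ne S(g)\}\bigr)\le m\delta .
\end{equation}
The random elements $gkg^{-1}$ are $\eps$-full, and $\Phi(h,gkg^{-1})=\Phi(hg,k)$. If $S(g)=S(g')$, then by \eqref{almost} we may apply Lemma \ref{agree} to $gkg^{-1}$ and $g'kg'^{-1}$, with $g_0=1$ and $g_1=h$. This gives $S(hg)=S(hg')$ for all $h\in G_1$. So left multiplication permutes the fibres of $S$, of which there are at most $m$. It follows that $S(g)=B_0$ for all $g\in G_0$.

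Fix $P\in B_0$. For each $Q\in\cQ_P$, choose $g_Q\in G_0$ such that $Pg_Q$ is fixed by $Q\cap vXv^{-1}$ for every value of $v$. By \eqref{almost} and the choice of $v$, with probability at least $1/m-|\cQ|(m\delta+(|I|+1)\eps)>0$ the following hold for all $Q\in\cQ_P$:
\begin{itemize}
\item $\Phi(g_Q,k)=B_0$;
\item each point $P'g_Qv$, with $P'\in I$, is fixed by the intersection of $X$ with a member of $\cP$;
\item $Qv$ is fixed by $Q^*\cap X$ for some $Q^*\in\cP$.
\end{itemize}
Then $Q^*\cap X$ also fixes $Pg_Qv$, so we may take $P^*=Q^*$ in \eqref{exact} with $g=g_Q$. Since $P\in B_0$, we get $x\in Q^*$. Thus $x$ fixes $Qv$, that is, $k\in Q$. So the non-trivial element $k$ of $R$ lies in every member of $\cQ_P$. This contradiction shows that some member of $\cP$ meets $R$ trivially.
\end{proof}

\subsection{The resulting quotients are virtually free}

\begin{prop}\label{quotient}
Let $D_0$ be a non-trivial virtually normal subgroup of $G$. There are a finite index subgroup $G_2\le G$, a normal subgroup $D$ of $G_2$, and an element $t\in D_0\cap G_2$, such that:
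\begin{enumerate}
\item[(a)] $D$ centralises $t$, and $t$ has infinite order in $G_2/D$;
\item[(b)] $G_2/D$ has no finitely generated one-ended subgroup;
\item[(c)] if $G$ is finitely presented, then $G_2/D$ is virtually free.
\end{enumerate}
\end{prop}

\begin{proof}
Take $R\le D_0$ from Proposition \ref{one}, and let $G_1$ be its normaliser. Let $\cK_R$ be the set of $K\in\cK$ with $K\cap R=1$. It is non-empty and $G_1$-invariant. For a subgroup $K$, write $K^\circ=K\cap G_1$.

Let $1\ne s\in R$ and $K\in\cK_R$. The coset $K$ is not fixed by any non-trivial power of $s$. So (T) gives $P\in\cP(s)$ such that every element of $P$ is conjugated into $K$ by a power of $s^a$. Then $P\in\cK_R$. Also $[P^\circ,s^a]\subseteq P\cap R=1$, whence $P^\circ\le K^\circ$. In summary:
\begin{equation}\label{contains}
\text{for each $K\in\cK_R$ there is $P\in\cP(s)\cap\cK_R$ such that $P^\circ\le K^\circ$ and $P^\circ$ centralises $s^a$.}
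\end{equation}
Fix $s$, and put $\cP'=\cP(s)\cap\cK_R$.

Suppose first that $\gen s$ meets each of its $G_1$-conjugates non-trivially, and take $P\in\cP'$. By Corollary \ref{parallel}, the group $G_1$ is a finite union of sets $P^\circ g\gen s$. Each of these is covered by finitely many cosets of $G_2=P^\circ\times\gen{s^a}$. So we may take $D=P^\circ$ and $t=s^a$, and the quotient is $\Z$.

Otherwise there is $1\ne s'\in R$ with $\gen s\cap\gen{s'}=1$. Applying \eqref{contains} for $s'$ and then for $s$, we find $P\in\cP'$ such that $P^\circ$ centralises non-trivial powers of both. Let $K\in\cK_R$. By Corollary \ref{parallel}, the $P^\circ$-orbit of the coset $K$ lies in finitely many $\gen s$-orbits, and also in finitely many $\gen{s'}$-orbits. As $R$ acts freely on the $G_1$-orbit of $K$, two such orbits of different kinds share at most one point. So the $P^\circ$-orbit is finite.

Hence $D_1=\bigcap_{K\in\cP'}K^\circ$ has finite index in $P^\circ$. By \eqref{contains} we have $D_1=\bigcap_{K\in\cK_R}K^\circ$, which is normal in $G_1$. Now choose $P\in\cP'$ afresh, so that $[P^\circ:D_1]$ is as small as possible. By \eqref{contains}, every $G_1$-conjugate of $P^\circ$ contains, and therefore equals, $K^\circ$ for some $K\in\cP'$. So the normaliser $G_2$ of $D=P^\circ$ in $G_1$ has finite index. We have $D=P\cap G_2$, and (a) holds with $t=s^a$.

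Write $\bar G=G_2/D$. For the rest of the proof we use the Cayley graphs of $G_2$ and $\bar G$ for a finite generating set which contains $t$. For a finite set $F\subseteq\bar G$, let $F^+$ be the set of $\bar x$ such that both of the rays $(\bar x\bar t^{\,n})_{n\ge0}$ and $(\bar x\bar t^{\,-n})_{n\ge0}$ meet $F$. This is a finite set containing $F$. We claim:
\begin{equation}\label{close}
\text{if $\bar x\notin F^+$ and $d\in D$, then $x$ and $xd$ are joined by a path whose image avoids $F$.}
\end{equation}
To see this, follow a ray which avoids $F$ to a distant point $xt^n$, read a fixed word for $d$ to reach $xt^nd=xdt^n$, and return to $xd$ above the same ray.

\emph{Proof of (b).} Suppose $\bar H\le\bar G$ is finitely generated and one-ended. If $\bar H$ has an element of infinite order, let $(h_n)$ be the powers of a lift of it. Otherwise, lift a bi-infinite geodesic of $\bar H$ to a path $(h_n)$ in a finitely generated subgroup $H\le G_2$ with image $\bar H$. In both cases Proposition \ref{cut} applies with $K=P$. A path in $G_2$ becomes a path in $G$ when we replace each generator by a fixed word. So there is a finite $F\subseteq\bar G$ such that, for large $n$, the image of every path from $h_{-n}$ to $h_n$ meets $F$. But $\bar H$ is one-ended, so for large $n$ some path from $\bar h_{-n}$ to $\bar h_n$ avoids $F^+$. Lifting this path and applying \eqref{close} gives a contradiction.

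\emph{Proof of (c).} We first show that $D$ is finitely generated. By (a) and (b), there is a finite set $F\subseteq\bar G$ whose complement has at least two infinite components. Take $x_1,x_2\in G_2$ whose images lie outside $F^+$ and in different components. Let $Z_i$ be the component of $x_i$ in the complement of the preimage of $F$. These sets are disjoint, and they are $D$-invariant by \eqref{close}. Let $Z$ be the component of $G_2\setminus Z_1$ which contains $Z_2$. Then $Z$ and its complement are both connected and $D$-invariant. The group $D$ acts freely, with finitely many orbits, on the set $\Delta$ of edges between them.

We use a parity argument familiar from the study of cutsets (see \cite{Ti}). Fix a finite presentation of $G_2$, and make $\Delta$ the vertex set of a locally finite graph by joining two edges which lie on a common relator loop. Each relator loop crosses each component of this graph an even number of times, and so every loop does. Any two edges of $\Delta$ lie on a loop which crosses each of them once and crosses no other edge of $\Delta$. So the graph is connected, and $D$ is finitely generated.

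Thus $\bar G$ is finitely presented. By Dunwoody's theorem \cite{Du}, it is the fundamental group of a finite graph of groups with finite edge groups, whose vertex groups are finitely generated and have at most one end. By (b) the vertex groups are finite, so $\bar G$ is virtually free.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The group $V$ contains a non-abelian free group, and the class of groups which embed in $V$ is closed under finite direct products and finite index overgroups (see \cite{BS,BeBl}). So (3) implies (2). By \cite{LS}, (2) implies (1).

Assume (1). Passing to a subgroup of finite index, we may suppose that $G$ is torsion-free. Put $D_0=G$. Suppose $D_{n-1}$ is non-trivial and virtually normal. Apply Proposition \ref{quotient} to it, pass to the preimage of a free subgroup of finite index in the quotient, and replace $t$ by a power. We obtain a homomorphism $\psi_n$ from a finite index subgroup of $G$ to a free group, and an element $t_n\in D_{n-1}$ with $\psi_n(t_n)\ne1$ which is centralised by $\ker\psi_n$. Put $D_n=D_{n-1}\cap\ker\psi_n$, which is again virtually normal.

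For $n'>n$ we have $t_{n'}\in\ker\psi_n$. So the $t_n$ commute and are independent. Since $G$ does not contain $\Z^\infty$, some $D_n$ is trivial. Then $(\psi_1,\dots,\psi_n)$ is injective on the intersection of the domains.
\end{proof}

\begin{proof}[Proof of Corollary \ref{typeF}]
The group $G$ is finitely presented and has finite virtual cohomological dimension, so Theorem \ref{main} applies. Bridson, Howie, Miller and Short \cite{BHMS} prove that a subgroup of type $FP_\infty$ of a finite direct product of free groups is virtually a direct product of finitely many finitely generated free groups. This gives the first statement.

Such a product is free or one-ended, whereas $\Z*\Z^2$ has infinitely many ends and contains $\Z^2$. If such a product $H$ has a non-abelian factor and has cohomological dimension $n$, then $H^n(H;\Z H)$ has infinite rank. So $H$ is not the fundamental group of a closed aspherical manifold.
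\end{proof}

\begin{proof}[Proof of Theorem \ref{noflat}]
We may suppose that $G$ is non-trivial, is torsion-free, and does not contain $\Z^2$. Apply Proposition \ref{quotient} with $D_0=G$. By (a) we have $D=1$. By (b), the group $G_2$ has no finitely generated one-ended subgroup. By the theorems of Grushko and Stallings \cite{St}, a finitely generated torsion-free group is a free product of infinite cyclic groups and one-ended groups. So $G_2$ is free.
\end{proof}

\begin{thebibliography}{99}

\bibitem{An} A.~V. Anisimov, Group languages, \emph{Kibernetika} 4 (1971), 18--24.

\bibitem{BeBl} D. Bennett and C. Bleak, A dynamical definition of f.g. virtually free groups, \emph{Internat. J. Algebra Comput.} 26 (2016), 105--121.

\bibitem{BBIP} A. Bishop, C. Bodart, L. Issini and D. Perego, Period growth and co-context-free groups, arXiv:2601.13058.

\bibitem{BMN} C. Bleak, F. Matucci and M. Neunh\"offer, Embeddings into Thompson's group $V$ and coCF groups, \emph{J. London Math. Soc.} 94 (2016), 583--597.

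\bibitem{BS} C. Bleak and O. Salazar-D\'iaz, Free products in R. Thompson's group $V$, \emph{Trans. Amer. Math. Soc.} 365 (2013), 5967--5997.

\bibitem{BDPR} C. Bodart, D. D'Angeli, D. Perego and E. Rodaro, A graph-theoretical characterisation of subgroups of Thompson's group $V$, arXiv:2608.02111.

\bibitem{BHMS} M.~R. Bridson, J. Howie, C.~F. Miller III and H. Short, The subgroups of direct products of surface groups, \emph{Geom. Dedicata} 92 (2002), 95--103.

\bibitem{Cr} \emph{A criterion for virtual freeness in Thompson's group $V$}, preprint, arXiv:2612.35299.

\bibitem{Du} M.~J. Dunwoody, The accessibility of finitely presented groups, \emph{Invent. Math.} 81 (1985), 449--457.

\bibitem{GW} E. Glasner and B. Weiss, Uniformly recurrent subgroups, \emph{Contemp. Math.} 631 (2015), 63--75.

\bibitem{HRRT} D.~F. Holt, S. Rees, C.~E. R\"over and R.~M. Thomas, Groups with context-free co-word problem, \emph{J. London Math. Soc.} 71 (2005), 643--657.

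\bibitem{HU} J.~E. Hopcroft and J.~D. Ullman, \emph{Introduction to Automata Theory, Languages, and Computation}, Addison-Wesley, 1979.

\bibitem{Ja} H. Jaspars, On context-free subgroups and R. Thompson's group $V$, arXiv:2608.01168.

\bibitem{Le} J. Lehnert, \emph{Gruppen von quasi-Automorphismen}, dissertation, Goethe-Universit\"at Frankfurt, 2008.

\bibitem{LS} J. Lehnert and P. Schweitzer, The co-word problem for the Higman--Thompson group is context-free, \emph{Bull. London Math. Soc.} 39 (2007), 235--241.

\bibitem{MS} D.~E. Muller and P.~E. Schupp, Groups, the theory of ends, and context-free languages, \emph{J. Comput. System Sci.} 26 (1983), 295--310.

\bibitem{Og} W. Ogden, A helpful result for proving inherent ambiguity, \emph{Math. Systems Theory} 2 (1968), 191--194.

\bibitem{St} J.~R. Stallings, On torsion-free groups with infinitely many ends, \emph{Ann. of Math.} 88 (1968), 312--334.

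\bibitem{Ti} \'A. Tim\'ar, Cutsets in infinite graphs, \emph{Combin. Probab. Comput.} 16 (2007), 159--166.

\end{thebibliography}
\end{document}
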